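\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{mainthm}[theorem]{Collision Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Ish}{\mathcal{I}}
\newcommand{\Qsh}{\mathcal{Q}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\LR}{c^{\lambda}_{\mu^1,\ldots,\mu^k}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}
\title{Collisions of points in the plane and Littlewood-Richardson coefficients}
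\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let disjoint finite subschemes of the plane move in flat families and run into
one another. We determine which schemes can be the limit of their union, given
the limits of the pieces. When all the limits are monomial, with staircases
$\mu^1,\ldots,\mu^k$ and $\lambda$, such a collision exists if and only if the
Littlewood-Richardson coefficient $\LR$ is nonzero.

The same condition decides which Hilbert-Samuel functions occur in a collision,
and when a product of Garsia-Haiman determinants is a derivative of another
such determinant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about \emph{collisions} of finite subschemes of the plane. Let
$X_1(t),\ldots,X_k(t)$ be flat families of such subschemes which are pairwise
disjoint for $t\neq0$. Their union has a flat limit $X$ at $t=0$, and $X$ is not
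determined by the schemes $X_j(0)$. The collision problem asks which $X$ can
occur. We solve this problem, and show that for monomial schemes the answer is
the Littlewood-Richardson rule.

For a partition $\lambda$ let $I_\lambda\subseteq\CC[x,y]$ be the ideal generated
by the monomials $x^{\lambda_i}y^{i-1}$, $i\geq1$. Let $\LR$ be the coefficient
of the Schur function $s_\lambda$ in $s_{\mu^1}\cdots s_{\mu^k}$. We prove that
\[
I_\lambda\text{ arises from a collision of }I_{\mu^1},\ldots,I_{\mu^k}
\quad\Longleftrightarrow\quad \LR\neq0 .
\]
Horn's inequalities, which govern the eigenvalues of a sum of Hermitian matrices,
therefore also govern collisions. By degeneration the same condition describes
exactly which Hilbert-Samuel functions occur in a collision, and which Jordan
types of a coordinate function. It also restricts the initial ideal and the
Hilbert function of every disjoint union of finite subschemes.

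For ideals which are not monomial the answer is a condition in linear algebra.
Haiman's $n!$ theorem attaches to an ideal $I$ of colength $n$ an ideal $J(I)$ of
colength $n!$ in $2n$ variables. We show that $I$ arises from a collision of
$I_1,\ldots,I_k$ if and only if $J(I)$ lies in the ideal generated by
$J(I_1),\ldots,J(I_k)$, written in disjoint sets of variables. Comparing the two
answers gives a new description of the nonzero Littlewood-Richardson
coefficients. If $\Delta_\lambda$ is the Garsia-Haiman determinant
(\S\ref{sec:iso}), then $\LR\neq0$ exactly when
$\Delta_{\mu^1}\cdots\Delta_{\mu^k}$ is a linear combination of partial
derivatives of $\Delta_\lambda$.

Collisions have been a tool in interpolation theory since the work of Hirschowitz
\cite{Hi}. Particular collisions, mostly of fat points, were computed by Ciliberto
and Miranda \cite{CM}, \'Evain \cite{Ev}, and Galuppi \cite{Ga}. The
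lexicographic staircase of a set of points is described in \cite{CeM} and
\cite{Le}, and bounds for the Hilbert function of a union of two sets of points
are given in \cite{GMS}. As far as we know there was no criterion for the
existence of a collision, even of two monomial schemes. In the interpolation
literature one usually requires in addition that $X_j(t)$ keep its isomorphism
type. Our conditions are necessary for that restricted problem but not sufficient
(\S\ref{sec:double}), and we do not solve it.

The nearest relative of our result is the theorem of Green and Klein \cite{Kle},
which says that Littlewood-Richardson coefficients control the Jordan types in a
short exact sequence of nilpotent operators. That theorem does not apply here. A
collision of $I_1$ and $I_2$ with limit $I$ gives a surjection
$\CC[x,y]/I\to\CC[x,y]/I_1$, but its kernel need not be isomorphic to
$\CC[x,y]/I_2$. It need not even be cyclic, as $I=(x,y)^2$ and $I_1=(x,y)$ show.

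The main new point is an elementary source for Horn's inequalities. The $r$-th
exterior power of an ideal over $\CC[x]$ can be regarded as a space of symmetric
polynomials in $r$ variables, and these spaces \emph{multiply} under disjoint
union. In the limit, the product rule for Schur polynomials gives all the Horn
inequalities with $r$ terms at once. The other tools are borrowed. We use the
solution of Horn's problem by Klyachko \cite{Kly} and Knutson and Tao \cite{KT},
and the identification of fixed points with Schur functions due to Nakajima
\cite{Na} and Vasserot \cite{Va}. The criterion for arbitrary ideals combines
Haiman's theorem \cite{Ha} with a dimension argument modelled on that of
Bridgeland, King, and Reid \cite{BKR}.

\section{Preliminary material}

\subsection{Notation and conventions}
Except in \S\ref{sec:charp} we work over $\CC$. Put $R=\CC[x,y]$. Partitions are
padded with infinitely many zeros, so that
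\[
I_\lambda=\bigoplus_{i\geq1}\CC[x]\,x^{\lambda_i}y^{i-1}.
\]
The $|\lambda|$ monomials outside $I_\lambda$ form the \emph{staircase} of
$\lambda$. We write $\ell(\lambda)$ for the number of nonzero parts and
$\lambda'$ for the conjugate partition.

Let $H_n$ be the Hilbert scheme of ideals of colength $n$ in $R$. It is smooth
and irreducible of dimension $2n$ \cite{Fo}. The Hilbert-Chow morphism $\pi$,
which sends an ideal to its underlying cycle, is proper. The ideals of colength
$n$ supported at a given point form an irreducible variety of dimension $n-1$
\cite{Br}.

\subsection{The variety of collisions}
Fix positive integers $n_1,\ldots,n_k$ with sum $n$, and put
$\HH=H_{n_1}\times\cdots\times H_{n_k}$. Let $U\subseteq\HH$ be the open set where
the supports are pairwise disjoint. Intersection of ideals is a morphism
$U\to H_n$. We denote its graph by $\Gamma$, and the closure of $\Gamma$ in
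$\HH\times H_n$ by $Z$.

A \emph{collision} is a point $(I_1,\ldots,I_k;I)$ of $Z$. Every point of $Z$ can
be reached from $\Gamma$ along a curve, so this agrees with the description in the
introduction. The variety $Z$ is irreducible of dimension $2n$ and stable under
$\GL_2$. It lies in the closed set
\[
F=\{(I_1,\ldots,I_k;I)\mid\pi(I)=\pi(I_1)+\cdots+\pi(I_k)\}.
\]
Since addition of cycles is a finite morphism, both projections
$p\colon Z\to\HH$ and $q\colon Z\to H_n$ are proper.

\begin{lemma}\label{lem:dim}
We have $\dim F=2n$. Suppose that $Y\subseteq F$ is closed, that each component of
$Y$ has dimension at least $2n$, and that $Y\cap(U\times H_n)=\Gamma$. Then $Y=Z$.
\end{lemma}

\begin{proof}
Consider the part of $F$ where $I$ is supported at $s$ points and $I_j$ at $s_j$
points. There the cycles move in a family of dimension $2s$. Once they are fixed,
$I$ moves in dimension $n-s$ and $I_j$ in dimension $n_j-s_j$. The total is
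$2n+s-\sum_js_j$. Now $s\leq\sum_js_j$, with equality only over $U$. This proves
the first claim, and shows that each component of $Y$ meets $U\times H_n$. Hence
$Y$ is the closure of $\Gamma$.
\end{proof}

\subsection{Horn's inequalities}
For a set $A=\{i_1<\cdots<i_r\}$ of positive integers put
\[
\alpha(A)=(i_r-r,\ldots,i_2-2,i_1-1),\qquad\lambda_A=\sum_{i\in A}\lambda_i .
\]
The map $\alpha$ is a bijection from sets of size $r$ to partitions with at most
$r$ parts. For sets $A_1,\ldots,A_k,B$ of size $r$, let $c(A_1,\ldots,A_k;B)$ be
the coefficient of $s_{\alpha(B)}$ in $s_{\alpha(A_1)}\cdots s_{\alpha(A_k)}$.

The next theorem is due to Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, and
its last sentence to Belkale \cite{Be}. See \cite{Fu} for an account which covers
any number of factors.

\begin{theorem}\label{thm:horn}
Let $\mu^1,\ldots,\mu^k,\lambda$ be partitions with $|\lambda|=\sum_j|\mu^j|$.
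Then $\LR\neq0$ if and only if
\[
\lambda_B\leq\mu^1_{A_1}+\cdots+\mu^k_{A_k}
\]
for all $r\geq1$ and all sets of size $r$ with $c(A_1,\ldots,A_k;B)\neq0$. It is
enough to impose the inequalities with $c(A_1,\ldots,A_k;B)=1$.
\end{theorem}

\subsection{Exterior powers of an ideal}
Fix $r\geq1$. For a commutative ring $O$ let
\[
\Lambda_r(O)=O[x][y_1,\ldots,y_r]^{\Sn_r}.
\]
Note that there is only one variable $x$. For $g_1,\ldots,g_r\in O[x,y]$ put
\[
[g_1,\ldots,g_r]=
\frac{\det\bigl(g_a(x,y_b)\bigr)_{1\leq a,b\leq r}}{\prod_{a<b}(y_b-y_a)}
\in\Lambda_r(O).
\]
This bracket is alternating and $O[x]$-multilinear. By the bialternant formula,
\[
[y^{i_1-1},\ldots,y^{i_r-1}]=s_{\alpha(A)}(y_1,\ldots,y_r)
\quad\text{for }A=\{i_1<\cdots<i_r\}.
\]
These Schur polynomials form an $O[x]$-basis of $\Lambda_r(O)$. So the bracket
identifies the exterior power $\bigwedge^r_{O[x]}O[x,y]$ with the ring
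$\Lambda_r(O)$.

For an ideal $I\subseteq O[x,y]$, let $E_r(I)\subseteq\Lambda_r(O)$ be the
$O[x]$-span of the brackets $[g_1,\ldots,g_r]$ with all $g_a\in I$. We need to
know $E_r(I)$ for general points, and for a deformation of a monomial ideal.

\begin{lemma}\label{lem:generic}
Let $K$ be a field, and let $I\subseteq K[x,y]$ be the ideal of finitely many
points $(a_m,b_m)\in K^2$ whose first coordinates are distinct. Then
\[
E_r(I)=\{G\in\Lambda_r(K)\mid G(a_m;b_m,y_2,\ldots,y_r)=0\text{ for all }m\}.
\]
\end{lemma}

\begin{proof}
Both sides are $K[x]$-submodules of $\Lambda_r(K)$, so we may compare them after
localizing at each maximal ideal of $K[x]$. At a maximal ideal other than the
ideals $(x-a_m)$, both sides become the whole module.

Localize at $(x-a_m)$. The other $x-a_{m'}$ become units, so the other points
impose no condition on either side. Use the $K[x]$-basis $e_i=(y-b_m)^i$,
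$i\geq0$, of $K[x,y]$. The localization of $I$ has basis
$(x-a_m)e_0,e_1,e_2,\ldots$. Hence $G$ belongs to the left side if and only if its
coefficients on the basis elements $[e_0,e_{i_2},\ldots,e_{i_r}]$ vanish at
$x=a_m$.

The polynomial $\prod_{a<b}(y_b-y_a)$ remains nonzero when $y_1=b_m$. So the
condition on the right side may be tested after multiplying by it, that is, on
determinants. Setting $y_1=b_m$ kills the determinant of $e_{i_1},\ldots,e_{i_r}$
if all the indices are positive. It sends the determinant of
$e_0,e_{i_2},\ldots,e_{i_r}$ to that of $e_{i_2},\ldots,e_{i_r}$ in the variables
$y_2,\ldots,y_r$. These smaller determinants are linearly independent over $K$.
So the two conditions on $G$ agree.
\end{proof}

\begin{lemma}\label{lem:special}
Let $O=\CC[[t]]$. Let $\Ish\subseteq O[x,y]$ be an ideal such that $O[x,y]/\Ish$
is a finite free $O$-module whose reduction modulo $t$ is $R/I_\lambda$.
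\begin{enumerate}
\item[(a)] The image of $E_r(\Ish)$ in $\Lambda_r(\CC)$ is
$\bigoplus_{|A|=r}\CC[x]\,x^{\lambda_A}s_{\alpha(A)}$.
\item[(b)] If $G\in\Lambda_r(O)$ and $tG\in E_r(\Ish)$, then $G\in E_r(\Ish)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the $O$-span of the staircase of $\lambda$. By Nakayama's lemma the
staircase is a basis of $O[x,y]/\Ish$, so $O[x,y]=\Ish\oplus D$. Let $f_i$ be the
component of $x^{\lambda_i}y^{i-1}$ in $\Ish$. This monomial lies in $I_\lambda$,
so its component in $D$ is divisible by $t$. Thus
\[
f_i\equiv x^{\lambda_i}y^{i-1}\pmod t .
\]
Let $\Ish'\subseteq\Ish$ be the $O[x]$-span of the $f_i$. The product of $x$ and a
staircase monomial is either in the staircase or of the form
$x^{\lambda_i}y^{i-1}$. The same is true of each power of $y$. Therefore $\Ish'+D$
is stable under multiplication by $x$ and contains all powers of $y$. It is then
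all of $O[x,y]$, and so $\Ish'=\Ish$.

It follows that $E_r(\Ish)$ is spanned over $O[x]$ by the elements
$f_A=[f_{i_1},\ldots,f_{i_r}]$. Since $f_A\equiv x^{\lambda_A}s_{\alpha(A)}$
modulo $t$, we get (a). For (b), write $tG=\sum_Ac_Af_A$ with $c_A\in O[x]$. The
reductions of the $f_A$ are linearly independent over $\CC[x]$, so each $c_A$ is
divisible by $t$. Now divide by $t$.
\end{proof}

\subsection{Fixed points and Schur functions}\label{sec:fixed}
Let $T=\CC^*$ act on the plane with weights $(1,-1)$. Its fixed points in $H_n$
are the ideals $I_\lambda$ with $|\lambda|=n$. We use $T$-equivariant Borel-Moore
homology $H^T_*$ with rational coefficients. It is a module over
$H_T^*(\mathrm{pt})=\QQ[\hbar]$, and we put
\[
\mathcal F_n=H_*^T(H_n)\otimes_{\QQ[\hbar]}\QQ(\hbar).
\]
By the localization theorem the classes $[I_\lambda]$ form a basis of
$\mathcal F_n$. Moreover, a class which comes from a closed $T$-stable subset is a
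linear combination of the classes of the fixed points in that subset.

For a partition $\rho$ of $n$, let $X_\rho^\circ\subseteq H_n$ consist of the
schemes supported at $\ell(\rho)$ distinct points, with local lengths
$\rho_1,\rho_2,\ldots$. This locus is irreducible of dimension $n+\ell(\rho)$.
Denote its closure by $X_\rho$, and put
\[
P_\rho=|\Aut\rho|\,[X_\rho]\in\mathcal F_n ,
\]
where $|\Aut\rho|$ is the product of the factorials of the multiplicities of the
nonzero parts. This is the class obtained from the vacuum by Nakajima's creation
operators of degrees $\rho_1,\rho_2,\ldots$, each labelled by the fundamental
class of the plane. Write $\mathsf p_\rho$ for the power sum symmetric function.

\begin{theorem}[\cite{Na}, \cite{Va}; see also \cite{LQW}]\label{thm:schur}
There are nonzero $u_1,u_2,\ldots\in\QQ(\hbar)$ such that the linear map $\Phi$
from symmetric functions to $\bigoplus_n\mathcal F_n$ given by
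\[
\Phi(\mathsf p_\rho)=u_{\rho_1}\cdots u_{\rho_{\ell(\rho)}}P_\rho
\]
sends every $s_\lambda$ to a nonzero multiple of $[I_\lambda]$.
\end{theorem}

In the references the creation operators are labelled by a coordinate axis, whose
class is $\pm\hbar$ times that of the plane. The constants $u_i$ absorb this factor
and the sign conventions. They also absorb the choice between $\lambda$ and
$\lambda'$, which replaces $u_i$ by $(-1)^{i-1}u_i$.

\subsection{The isospectral Hilbert scheme}\label{sec:iso}
Let $S=\CC[x_1,y_1,\ldots,x_n,y_n]$, with $\Sn_n$ permuting the indices. The ring
$S$ acts on itself by differentiation, and $\Ann$ will denote the annihilator for
this action. If $x^{a_1}y^{b_1},\ldots,x^{a_n}y^{b_n}$ is the staircase of
$\lambda$, the \emph{Garsia-Haiman determinant} is
\[
\Delta_\lambda=\det\bigl(x_i^{a_j}y_i^{b_j}\bigr)_{1\leq i,j\leq n}.
\]
The fibres of the isospectral Hilbert scheme over $H_n$ have the following
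properties.

\begin{theorem}[Haiman \cite{Ha}]\label{thm:haiman}
There are $\Sn_n$-stable ideals $J(I)\subseteq S$, for $I\in H_n$, such that the
quotients $S/J(I)$ form a flat family over $H_n$ and:
\begin{enumerate}
\item[(a)] $S/J(I)$ is the regular representation of $\Sn_n$, and is supported on
the set of orderings of the cycle $\pi(I)$. It is reduced if $I$ is the ideal of
$n$ distinct points.
\item[(b)] For each $i$, $J(I)\cap\CC[x_i,y_i]$ is the ideal $I$ written in the
variables $x_i,y_i$.
\item[(c)] $J(I_\lambda)=\Ann(\Delta_\lambda)$.
\end{enumerate}
\end{theorem}

Divide $\{1,\ldots,n\}$ into consecutive blocks of sizes $n_1,\ldots,n_k$, and put
$W=\Sn_{n_1}\times\cdots\times\Sn_{n_k}$. For $(I_1,\ldots,I_k)\in\HH$ we let
$J(I_1,\ldots,I_k)\subseteq S$ be the ideal generated by the $J(I_j)$, each
written in the variables of its own block. The quotient by this ideal is the
tensor product of the $k$ separate quotients, so it is the regular representation
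of $W$. A product $\Delta_{\mu^1}\cdots\Delta_{\mu^k}$ is always read with the
same convention on the variables.

\section{Statement and proof of the collision theorem}
\setcounter{subsection}{1}
\setcounter{theorem}{0}

\begin{mainthm}\label{thm:main}
Let $n=n_1+\cdots+n_k$.
\begin{enumerate}
\item[(a)] A point $(I_1,\ldots,I_k;I)$ of $\HH\times H_n$ is a collision if and
only if $J(I)\subseteq J(I_1,\ldots,I_k)$.
\item[(b)] Let $\mu^j$ be a partition of $n_j$ for each $j$, and let $\lambda$ be
a partition of $n$. The following are equivalent:
\begin{enumerate}
\item[(i)] $(I_{\mu^1},\ldots,I_{\mu^k};I_\lambda)$ is a collision;
\item[(ii)] $\LR\neq0$;
\item[(iii)] $\Delta_{\mu^1}\cdots\Delta_{\mu^k}$ is a linear combination of
partial derivatives of $\Delta_\lambda$.
\end{enumerate}
\end{enumerate}
\end{mainthm}

\begin{proof}
Steps 1--3 show that (i) implies (ii), and Steps 4 and 5 give the converse. Step 6
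proves (a), and Step 7 deduces that (i) and (iii) are equivalent.

\step{1}
Assume (i). Let $\Gamma^\circ\subseteq\Gamma$ be the locus where the union consists
of $n$ reduced points with distinct first coordinates. It is a dense open subset
of $Z$. Choose an irreducible curve in $Z$ which passes through the given
collision and meets $\Gamma^\circ$. Normalize it, and complete it at a point over
the collision. With $O=\CC[[t]]$ and $K=\CC((t))$, this gives ideals
\[
\Ish_1,\ldots,\Ish_k,\ \Ish\ \subseteq\ O[x,y]
\]
whose quotients are finite and free over $O$, and whose special fibres are
$I_{\mu^1},\ldots,I_{\mu^k},I_\lambda$.

After a finite extension of $K$ we may suppose that $\Ish K[x,y]$ is the ideal of
$n$ points of $K^2$ with distinct first coordinates. These points fall into $k$
disjoint groups, and $\Ish_jK[x,y]$ is the ideal of the $j$-th group.

\step{2}
We claim that for every $r\geq1$ there is an inclusion
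\begin{equation}\label{eq:product}
E_r(\Ish_1)\,E_r(\Ish_2)\cdots E_r(\Ish_k)\subseteq E_r(\Ish)
\end{equation}
in the ring $\Lambda_r(O)$. Take $G_j\in E_r(\Ish_j)$ and put $G=G_1\cdots G_k$.
If $(a,b)$ is a point of the $j$-th group, then $G_j(a;b,y_2,\ldots,y_r)=0$ by
Lemma~\ref{lem:generic}. So $G$ satisfies this condition at all $n$ points. The
other inclusion in Lemma~\ref{lem:generic} now gives $G\in E_r(\Ish K[x,y])$. This
means that $t^eG\in E_r(\Ish)$ for some $e\geq0$. Since $G\in\Lambda_r(O)$,
repeated use of Lemma~\ref{lem:special}(b) shows that $G\in E_r(\Ish)$.

\step{3}
Reduce \eqref{eq:product} modulo $t$ and apply Lemma~\ref{lem:special}(a). For any
sets $A_1,\ldots,A_k$ of size $r$ we obtain
\[
x^{\mu^1_{A_1}+\cdots+\mu^k_{A_k}}\;s_{\alpha(A_1)}\cdots s_{\alpha(A_k)}
\ \in\ \bigoplus_{|B|=r}\CC[x]\,x^{\lambda_B}s_{\alpha(B)} .
\]
Compare the coefficients of $s_{\alpha(B)}$. If $c(A_1,\ldots,A_k;B)\neq0$, then
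$x^{\lambda_B}$ must divide the power of $x$ on the left, and so
\[
\lambda_B\leq\mu^1_{A_1}+\cdots+\mu^k_{A_k}.
\]
Since $|\lambda|=\sum_j|\mu^j|$, Theorem~\ref{thm:horn} gives (ii).

\step{4}
We now let $Z$ act as a correspondence. Because $\HH$ is smooth, its homology
classes can be regarded as cohomology classes and pulled back to $Z$. Because $q$
is proper, we can then define a $\QQ(\hbar)$-linear map
\[
m\colon\mathcal F_{n_1}\otimes\cdots\otimes\mathcal F_{n_k}\longrightarrow\mathcal F_n,
\qquad m(\gamma)=q_*\bigl(p^*\gamma\cap[Z]\bigr).
\]
This map respects supports in the following sense. Let $V\subseteq\HH$ be a closed
$T$-stable subvariety of dimension $e$. Its cohomology class has support in $V$,
and $\dim Z=\dim\HH$. Therefore $p^*[V]\cap[Z]$ is naturally a class in
$H^T_{2e}(p^{-1}V)$, and $m[V]$ comes from $H^T_{2e}(q(p^{-1}V))$.

Let $\rho^j$ be a partition of $n_j$, and let $\rho$ be the partition formed by
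all the parts of all the $\rho^j$. We claim that
\begin{equation}\label{eq:mult}
m(P_{\rho^1}\otimes\cdots\otimes P_{\rho^k})=P_\rho .
\end{equation}
Take $V=X_{\rho^1}\times\cdots\times X_{\rho^k}$, so that $e=n+\ell(\rho)$. The
cycle of a scheme in $q(p^{-1}V)$ has the form $\sum_i\rho_iz_i$, where the points
$z_i$ may coincide. If they are distinct, the scheme lies in $X_\rho^\circ$. If
not, it lies in some $X^\circ_\sigma$ with $\ell(\sigma)<\ell(\rho)$, and these
loci have dimension less than $e$. Hence $m[V]=d\,[X_\rho]$ for a number $d$ which
can be computed over $X^\circ_\rho$.

At a point of $p^{-1}V$ over $X_\rho^\circ$ the points $z_i$ are distinct. Such a
point therefore lies in $\Gamma$, where $p$ is an isomorphism onto $U$. So over
$X^\circ_\rho$ the class $p^*[V]\cap[Z]$ is the fundamental class of
$U\cap\prod_jX^\circ_{\rho^j}$, and $d$ is the degree of the map from this variety
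to $X_\rho^\circ$. That degree is the number of ways to distribute the connected
components of a scheme of type $\rho$ into groups of types
$\rho^1,\ldots,\rho^k$. It equals $|\Aut\rho|/\prod_j|\Aut\rho^j|$, which proves
\eqref{eq:mult}.

\step{5}
We have $\mathsf p_{\rho^1}\cdots\mathsf p_{\rho^k}=\mathsf p_\rho$, and the power
sums form a basis. So \eqref{eq:mult} says that
\[
m\bigl(\Phi(f_1)\otimes\cdots\otimes\Phi(f_k)\bigr)=\Phi(f_1\cdots f_k)
\]
for all symmetric functions $f_j$ of degree $n_j$. Take $f_j=s_{\mu^j}$. By
Theorem~\ref{thm:schur},
\[
m\bigl([I_{\mu^1}]\otimes\cdots\otimes[I_{\mu^k}]\bigr)
=\sum_{\lambda}v_\lambda\,\LR\,[I_\lambda]
\]
with all $v_\lambda\in\QQ(\hbar)$ nonzero. On the other hand, the left side comes
from the closed $T$-stable set $q\bigl(p^{-1}(I_{\mu^1},\ldots,I_{\mu^k})\bigr)$.
By localization only the fixed points in that set can appear on the right. Thus
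if $\LR\neq0$ then $I_\lambda$ belongs to that set, which is (i).

\step{6}
Let $Y\subseteq\HH\times H_n$ be the set where $J(I)\subseteq J(I_1,\ldots,I_k)$.
We will apply Lemma~\ref{lem:dim} to $Y$. Put
\[
M=S/J(I),\qquad M'=S/J(I_1,\ldots,I_k).
\]
The only $W$-invariants in $M'$ are the constants. A $W$-equivariant $S$-linear
map $M\to M'$ must therefore send $1$ to a constant. Hence $Y$ is the locus where
$\Hom_S(M,M')^W\neq0$.

Let $L$ be the $2n$-dimensional space of linear forms in $S$. Each $v\in L$ acts
on $\Hom_\CC(M,M')$ by $\phi\mapsto v\phi-\phi v$, and these operators commute.
The $W$-invariant part of their Koszul complex has terms
\[
C^i=\Bigl(\textstyle\bigwedge^iL^*\otimes\Hom_\CC(M,M')\Bigr)^W,
\qquad0\leq i\leq2n .
\]
Its cohomology in degree zero is $\Hom_S(M,M')^W$. Outside $F$ the modules $M$ and
$M'$ have disjoint supports. A general $v\in L$ then acts invertibly on
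$\Hom_\CC(M,M')$, and the complex is exact.

By Theorem~\ref{thm:haiman} the $C^i$ form vector bundles on $\HH\times H_n$. Let
\[
0\longrightarrow C_{2n}\longrightarrow\cdots\longrightarrow C_1\longrightarrow C_0
\]
be the dual complex, and let $\Qsh$ be the cokernel of its last map. The fibre of
$\Qsh$ at a point is dual to $\Hom_S(M,M')^W$. So $Y$ is the support of $\Qsh$,
and is a closed subset of $F$.

The variety $\HH\times H_n$ is smooth of dimension $4n$, and $F$ has codimension
$2n$ in it by Lemma~\ref{lem:dim}. Our complex has length $2n$ and is exact off
$F$. By the acyclicity lemma of Peskine and Szpiro \cite{PS} it is therefore a
resolution of $\Qsh$. In particular $\Qsh$ has projective dimension at most $2n$.
At the generic point of a component of $Y$ the stalk of $\Qsh$ is nonzero of
finite length. The Auslander-Buchsbaum formula shows that its projective dimension
is the codimension of that component. So every component of $Y$ has dimension at
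least $2n$.

It remains to describe $Y$ over $U$. At a point of $\Gamma^\circ$, the rings $M'$
and $M$ are the coordinate rings of a reduced $W$-orbit and of the reduced
$\Sn_n$-orbit containing it. Thus $\Gamma^\circ\subseteq Y$, and so
$\Gamma\subseteq Y$ because $Y$ is closed. Conversely, take a point of $Y$, and
intersect the inclusion $J(I)\subseteq J(I_1,\ldots,I_k)$ with $\CC[x_i,y_i]$ for
an index $i$ in the $j$-th block. By Theorem~\ref{thm:haiman}(b) we get
$I\subseteq I_j$. Over $U$ the ideal $\bigcap_jI_j$ has colength $n$, so it equals
$I$. Hence $Y\cap(U\times H_n)=\Gamma$. Lemma~\ref{lem:dim} now gives $Y=Z$, which
is (a).

\step{7}
Put $\Delta'=\Delta_{\mu^1}\cdots\Delta_{\mu^k}$. The factors involve disjoint
sets of variables, so Theorem~\ref{thm:haiman}(c) gives
$J(I_{\mu^1},\ldots,I_{\mu^k})=\Ann(\Delta')$. By (a), condition (i) is equivalent
to $\Ann(\Delta_\lambda)\subseteq\Ann(\Delta')$. By Macaulay duality, the
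polynomials killed by $\Ann(\Delta_\lambda)$ are exactly the linear combinations
of partial derivatives of $\Delta_\lambda$. So (i) is equivalent to (iii).
\end{proof}

\noindent\textbf{Remark.} For $r=1$ the inclusion \eqref{eq:product} is the
familiar $\Ish_1\cdots\Ish_k\subseteq\Ish$. With two factors it gives Weyl's
inequalities $\lambda_{i+j-1}\leq\mu^1_i+\mu^2_j$. The higher exterior powers give
more, as \S\ref{sec:obstruction} shows.

\medskip
Since $Z$ is closed and stable under $\GL_2$, we may degenerate any collision to a
monomial one. Three ways of doing this give the corollaries below.

\begin{corollary}\label{cor:initial}
Let $X_1,\ldots,X_k$ be pairwise disjoint finite subschemes of the affine plane,
and fix any term order. If their initial ideals are $I_{\mu^1},\ldots,I_{\mu^k}$,
and the initial ideal of their union is $I_\lambda$, then $\LR\neq0$.
\end{corollary}

\begin{proof}
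On finitely many ideals a term order is represented by a single integral weight
vector. The initial ideals are thus the limit of a point of $\Gamma$ under a
one-parameter subgroup of $\GL_2$, and so form a collision.
\end{proof}

\begin{corollary}\label{cor:jordan}
There is a collision $(I_1,\ldots,I_k;I)$ in which $x$ acts nilpotently on
$R/I_1,\ldots,R/I_k,R/I$, with Jordan types $\mu^1,\ldots,\mu^k,\lambda$, if and
only if $\LR\neq0$.
\end{corollary}

\begin{proof}
The Jordan type of $x$ on $R/I_\lambda$ is $\lambda$, so the condition is
sufficient. Conversely, suppose that $x$ is nilpotent of type $\lambda$ on $R/I$.
Rescaling $x$ degenerates $R/I$ to its associated graded ring for the $x$-adic
filtration. The limit ideal is $\bigoplus_{a\geq0}x^ag_a(y)\CC[y]$, where
\[
\deg g_a=\dim\,x^a(R/I)/x^{a+1}(R/I)=\lambda'_{a+1}.
\]
Rescaling $y$ then replaces each $g_a$ by its leading term, and produces
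$I_\lambda$. Apply both degenerations to all $k+1$ ideals at once, and use the
theorem.
\end{proof}

If $I$ is supported at the origin and $\mathfrak m$ is the maximal ideal of $R/I$,
its Hilbert-Samuel function is $h(d)=\dim\mathfrak m^d/\mathfrak m^{d+1}$. For any
finitely supported function $h$ on the nonnegative integers, define a partition
$\lambda(h)$ by
\[
\lambda(h)_i=\#\{d\geq0\mid h(d)\geq i\}.
\]

\begin{corollary}\label{cor:hilbert}
Let $h_1,\ldots,h_k,h$ be Hilbert-Samuel functions of ideals supported at the
origin.
\begin{enumerate}
\item[(a)] There is a collision at the origin whose ideals have these
Hilbert-Samuel functions if and only if
$c^{\lambda(h)}_{\lambda(h_1),\ldots,\lambda(h_k)}\neq0$.
\item[(b)] This coefficient is also nonzero whenever $h_1,\ldots,h_k$ and $h$ are
the $h$-vectors of pairwise disjoint finite subschemes of $\PP^2$ and of their
union.
\end{enumerate}
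\end{corollary}

\begin{proof}
Consider the Borel subgroup of substitutions $x\mapsto ax+by$, $y\mapsto cy$. It
preserves exactly one subspace of each dimension in the space $R_d$ of forms of
degree $d$. A Borel-fixed ideal whose quotient has Hilbert function $h$ therefore
has degree $d$ part $y^{h(d)}R_{d-h(d)}$, and so is $I_{\lambda(h)}$.

Rescaling the plane degenerates an ideal supported at the origin to its tangent
cone, a homogeneous ideal with the same Hilbert-Samuel function. The homogeneous
ideals with a fixed Hilbert function form a projective variety. So Borel's fixed
point theorem shows that $I_{\lambda(h)}$ has Hilbert-Samuel function $h$, and
likewise for each $h_j$. The theorem now gives sufficiency in (a).

For necessity, pass to tangent cones. The collisions of homogeneous ideals with
Hilbert functions $h_1,\ldots,h_k,h$ then form a nonempty projective variety
stable under $\GL_2$. It has a Borel-fixed point, which must be
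$(I_{\lambda(h_1)},\ldots,I_{\lambda(h_k)};I_{\lambda(h)})$.

For (b), choose a line at infinity which misses all the schemes. Rescaling
degenerates their affine ideals to the ideals of top-degree forms, whose quotients
have the $h$-vectors as Hilbert functions. Now apply (a).
\end{proof}

\section{Examples}

In this section $k=2$, and we write $\mu$ and $\nu$ for $\mu^1$ and $\mu^2$.

\subsection{Two parallel tangent vectors}
Let $\mu=\nu=(2)$, so that both ideals are $(x^2,y)$. Since
$s_2s_2=s_4+s_{31}+s_{22}$, there are three monomial collisions. They are realized
by the following families.
\[
\begin{array}{c|c|c|c}
\lambda&X_1(t)&X_2(t)&\text{limit of the union}\\\hline
(4)&(0,0),\,(t,0)&(2t,0),\,(3t,0)&(x^4,y)\\
(3,1)&(0,0),\,(t,0)&(2t,0),\,(3t,t^2)&(x^3,xy,y^2)\\
(2,2)&(0,0),\,(t,0)&(0,t),\,(t,t)&(x^2,y^2)
\end{array}
\]
For the last row, condition (iii) of the theorem is the identity
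\[
\partial_{y_1}\partial_{y_2}\Delta_{(2,2)}=\pm(x_1-x_2)(x_3-x_4).
\]

\subsection{Collisions along parallel lines}
Take $N$ horizontal lines and a permutation $w\in\Sn_N$. Let $X_1$ have $\mu_i$
points on the $i$-th line, and let $X_2$ have $\nu_{w(i)}$ other points on it. For
the lexicographic order with $x>y$, the rows of the staircase of a set of points
are its numbers of points on horizontal lines, sorted in decreasing order
(\cite{CeM}, \cite{Le}). So the three staircases are $\mu$, $\nu$, and the
decreasing rearrangement of $(\mu_i+\nu_{w(i)})_i$.

For $w$ the identity this is the classical collision which adds the rows of two
staircases. In general Corollary~\ref{cor:initial} recovers the
Parthasarathy-Ranga Rao-Varadarajan components of a tensor product of
$\GL_N$-modules.

\subsection{An obstruction from the second exterior power}\label{sec:obstruction}
Let $\mu=\nu=(2,2)$ and $\lambda=(4,2,1,1)$. Then
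\[
I_\mu=I_\nu=(x^2,y^2),\qquad I_\lambda=(x^4,x^2y,xy^2,y^4).
\]
The colengths add up, and $I_\mu I_\nu\subseteq I_\lambda\subseteq I_\mu\cap I_\nu$.
Nevertheless this is not a collision. Indeed $[x^2,y^2]=x^2(y_1+y_2)$ lies in
$E_2(I_\mu)$, and its square is $x^4(s_2+s_{11})$. In an element of
$E_2(I_\lambda)$ the coefficient of $s_2$ is divisible by
$x^{\lambda_1+\lambda_4}=x^5$. This contradicts Step 3.

\subsection{Two double points}\label{sec:double}
Let $\mu=\nu=(2,1)$, so that both ideals are $(x,y)^2$. We have
\[
s_{21}s_{21}=s_{42}+s_{411}+s_{33}+2s_{321}+s_{3111}+s_{222}+s_{2211}.
\]
So seven of the eleven monomial ideals of colength six occur. By
Corollary~\ref{cor:hilbert} the possible Hilbert-Samuel functions of the limit are
$(1,2,2,1)$ and $(1,2,3)$.

The second of these is obtained by shrinking two general triangles to the origin.
It cannot be obtained if $X_1(t)$ and $X_2(t)$ are required to be double points
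for every $t$. In that case their union lies on the double of the line joining
them, and so the limit ideal contains a quadratic form. Fixing the isomorphism
types is thus a strictly stronger requirement.

\section{Further remarks}

\subsection{Positive characteristic}\label{sec:charp}
The definition of a collision makes sense over any algebraically closed field, and
the list of monomial collisions does not depend on the field.

\begin{proposition}
Conditions {\rm(i)} and {\rm(ii)} of Theorem~\ref{thm:main} are equivalent over
every algebraically closed field.
\end{proposition}

\begin{proof}
Steps 1--3 hold in any characteristic. They give the Horn inequality whenever
$c(A_1,\ldots,A_k;B)$ is nonzero in the field, and in particular whenever it
equals $1$. By the last sentence of Theorem~\ref{thm:horn}, (i) implies (ii).

For the converse, form the Hilbert schemes and the graph $\Gamma$ over $\ZZ$, and
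let $\mathcal Z$ be the closure of the graph. It is integral and flat over $\ZZ$,
so each geometric fibre $Y$ has pure dimension $2n$. The graph is closed over $U$,
so $Y$ meets $U\times H_n$ in the graph. The equations
\[
\det(f\mid R/I)=\prod_j\det(f\mid R/I_j),
\]
for polynomials $f$ with indeterminate coefficients, are defined over $\ZZ$ and
hold on $\mathcal Z$. Hence $Y\subseteq F$. Lemma~\ref{lem:dim} is valid in every
characteristic, since the punctual Hilbert scheme of length $n$ always has
dimension $n-1$ \cite{Ia}. So $Y$ is the variety of collisions over our field.

The given monomial ideals define a section over $\operatorname{Spec}\ZZ$. If (ii)
holds, then the generic point of this section lies in $\mathcal Z$ by
Theorem~\ref{thm:main}. The whole section then lies in $\mathcal Z$, which gives
(i).
\end{proof}

\subsection{Descent along monomial covers}
Let $\varphi(x,y)=(x^a,y^b)$ with $a,b\geq1$. This is a finite flat map of the
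plane, so it pulls collisions back to collisions. For monomial schemes the converse
holds as well, although a family realizing the collision upstairs need not be a
pullback.

\begin{corollary}
A tuple of monomial ideals is a collision if and only if its pullback by $\varphi$
is a collision.
\end{corollary}

\begin{proof}
Pullback multiplies the row lengths of a staircase by $a$ and the column lengths
by $b$. The inequalities of Theorem~\ref{thm:horn} are homogeneous, so the first
operation does not affect whether $\LR$ vanishes. Neither does the second, because
$\LR$ is unchanged when all the partitions are conjugated.
\end{proof}

We do not know an equally explicit criterion for ideals which are not monomial,
nor any criterion in dimension three or more.

\end{document}
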